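\documentclass[10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\rk}{\rho_{\fk}}
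\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tr}{Tr}

\title[The spectrum of boundary Gaudin Hamiltonians]{The joint spectrum of boundary Gaudin Hamiltonians for quasi-split symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We determine the joint spectrum of the boundary Gaudin Hamiltonians attached to a quasi-split involution of a simple Lie algebra, such as the Chevalley involution. For real spectral parameters the spectrum is simple on every multiplicity space of the fixed point subalgebra. This holds in types $A$, $B$, $D$, $E$ and $G$, in type $C$ for a generic boundary parameter, and in type $F_4$ for part of the multiplicity spaces. In all types the joint eigenvalues correspond bijectively to equivariant opers satisfying local conditions.

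Unlike in the model without boundaries, different multiplicity spaces share eigenvalues. We describe these coincidences by Lagrangian subspaces over $\mathbb{F}_2$. The key step is a Fourier self-duality of the Weyl denominators of the conjugates of the fixed point subalgebra.
\end{abstract}
\maketitle

\section{Introduction}

Let $\fg$ be a complex simple Lie algebra and $\theta$ an involutive automorphism, with $(+1)$-eigenspace $\fk$ and $(-1)$-eigenspace $\fp$. For an orthonormal basis $\{x_a\}$ of $\fg$ put $\varpi:=\sum_ax_a\otimes x_a$, $\widetilde{\varpi}:=(\theta\otimes\textup{id})\varpi$ and $\widetilde{\Omega}:=\sum_a\theta(x_a)x_a$. Let $z_1,\ldots,z_N$ be nonzero numbers with distinct squares. Folding and contracting the rational $r$-matrix along $\theta$ gives the commuting \emph{boundary Gaudin Hamiltonians}
\begin{equation}\label{Hi}
H_i:=\sum_{j\neq i}\Bigl(\frac{\varpi_{ij}}{z_i-z_j}+\frac{\widetilde{\varpi}_{ij}}{z_i+z_j}\Bigr)+\frac{\widetilde{\Omega}_i}{2z_i}\qquad(1\leq i\leq N)
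\end{equation}
on a tensor product $V=V_{\lambda_1}\otimes\cdots\otimes V_{\lambda_N}$ of finite dimensional irreducible $\fg$-modules. They commute with $\fk$, so they act on the multiplicity spaces $\cH_\tau:=\Hom_{\fk}(E_\tau,V)$, where $E_\tau$ is the irreducible $\fk$-module of highest weight $\tau$. We study their joint spectrum when $\theta$ is \emph{quasi-split}, which means that $\fp$ contains a regular element of $\fg$. The main example is the Chevalley involution.

The $H_i$ belong to the image of a commutative algebra $\cA$ of higher Hamiltonians (Definition \ref{defA}). Our main result, Theorem \ref{main}, contains the following statement.
\begin{quote}
\emph{If $\fg$ is of type $A$, $B$, $D$, $E$ or $G$ and the $z_i$ are real, then $\cA$ is diagonalisable with simple spectrum on every $\cH_\tau$.}
\end{quote}
No genericity is required of the $z_i$, the $\lambda_i$ or $\tau$. In type $C$ the same holds after adding a boundary term to \eqref{Hi}, with any real coupling constant outside $\frac12\ZZ$. For $F_4$, and for $C_n$ ($n\geq3$) without the boundary term, we prove simplicity only when $\tau+\rk$ is dominant for $\fg$. In all types we identify the joint eigenvalues with equivariant opers (Theorem \ref{opers}).

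The difficulty is that $\cA$ does not in general separate the $\fk$-types. A joint eigenvalue determines $\tau+\rk$ only up to a Weyl group which is usually larger than that of $\fk$, and a joint eigenspace is a multiplet of several $\fk$-types. We show that their multiplicities define a function on a vector space over $\mathbb{F}_2$ which equals its own Fourier transform. Since it is nonnegative, it is maximal at the origin, where its value is controlled by a cyclic vector. It follows that the function is the indicator function of a Lagrangian subspace (Theorem \ref{multiplet}). For $E_8\supset\mathfrak{so}_{16}$, for instance, a joint eigenspace with regular $\tau+\rk$ is the sum of exactly sixteen inequivalent $\mathfrak{so}_{16}$-modules.

We now place these results in context. Folded and contracted $r$-matrices are the building blocks of the asymptotic boundary KZB equations for $N$-point spherical functions \cite{SR,RS}. Stokman \cite{St} explained their integrability algebraically and arranged the resulting operators in a degeneration scheme, which includes Gaudin Hamiltonians of type $C_N$ for the Chevalley involution. The operators \eqref{Hi} are the rational counterparts of these and go back to Skrypnyk \cite{Sk}. Vicedo and Young \cite{VY1,VY2} constructed the higher Hamiltonians following \cite{FFRe}, developed a Bethe ansatz, and raised the question of its completeness. Lacroix and Vicedo \cite{LV} conjectured a description of the spectrum by cyclotomic opers.

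Without boundaries, simplicity of the spectrum is due to Mukhin, Tarasov and Varchenko \cite{MTV} in type $A$ and to Rybnikov \cite{Ry2} in general. Rybnikov's proof rests on the cyclicity theorem of Feigin, Frenkel and Rybnikov \cite{FFRy}, and on the fact that the Gaudin algebra separates isotypic components. Section \ref{Scyc} and Subsection \ref{Sop} adapt the methods of these two papers. Sections \ref{Str} and \ref{Sfour} supply the replacement for the separation property.

For $N=1$ our theorem gives a commutative subalgebra of $U(\fg)^{\fk}$ which resolves all multiplicities in the branching from $\fg$ to $\fk$. Finding such a subalgebra is known as the missing label problem. Its relation with integrable models was explored for $\mathfrak{sl}_3\supset\mathfrak{so}_3$ in \cite{JZ,CSV}, and Poisson-commutative subalgebras of $S(\fg)^{\fk}$ were constructed by Panyushev and Yakimova \cite{PY}.\\

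The paper is organised in the following way. Section \ref{Sctx} collects the facts we need about symmetric pairs and the critical level. In Section \ref{Sham} we define $\cA$ as a centraliser and identify it with the algebra produced by the Feigin--Frenkel centre. Section \ref{Scyc} constructs cyclic vectors and solves the model in a regular magnetic field. In Section \ref{Str} we prove a Weyl group symmetry for traces of Hamiltonians, and in Section \ref{Sfour} the Fourier identity. The main theorems follow in Section \ref{Smain}. Section \ref{Sex} contains examples and an application to principal series representations.
\vspace{.2cm}\\
\noindent
{\it Conventions:} $(\cdot,\cdot)$ is the Killing form of $\fg$. For $a\in\fg$ we write $a_i$ for its action on the $i$-th factor of $V$. A commutative algebra has simple spectrum on a module if all generalised joint eigenspaces are one-dimensional.

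\section{Representation theoretic context}\label{Sctx}

\subsection{Quasi-split symmetric pairs}
Let $e_i,f_i,\alpha_i^\vee$ ($1\leq i\leq r$) be Chevalley generators of $\fg$, with Cartan subalgebra $\mathfrak{h}$, root system $R$ and Weyl group $W$. Let $\nu$ be a diagram automorphism with $\nu^2=1$, and set
\[
\theta(e_i):=-e_{\nu(i)},\qquad\theta(f_i):=-f_{\nu(i)}.
\]
Thus $\theta=\nu\circ\exp(\pi\sqrt{-1}\ad\rho^\vee)$. Up to conjugacy these are all quasi-split involutions, and $\nu=-w_0$ gives the Chevalley involution. The principal nilpotent element $f:=\sum_if_i$ lies in an $\mathfrak{sl}_2$-triple $(e,2\rho^\vee,f)$ with $e,f\in\fp$. Let $K$ be the connected subgroup with Lie algebra $\fk$ of the simply connected group $G$ of $\fg$.

The space $\ft:=\mathfrak{h}^\nu$ is a Cartan subalgebra of $\fk$ containing $\rho^\vee$. The restrictions $\overline{\alpha}:=\alpha|_{\ft}$ ($\alpha\in R$) form a root system $\overline{R}$ with Weyl group $\Gamma:=W^\nu$. It contains the root system $R_{\fk}$ of $\fk$. In both systems a root is positive if it is positive on $\rho^\vee$. We write $W_{\fk}$ and $\rk$ for the Weyl group and the half-sum of positive roots of $\fk$. A real weight $\Lambda\in\ft^*$ is called \emph{dominant} if $(\Lambda,\overline{\alpha}_i)\geq0$ for all $i$. We will use that the restriction map $S(\fg)^{\fg}\rightarrow S(\ft)^\Gamma$ is surjective, cf. \cite[\S6]{Sp}.

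Throughout we fix a character $\gamma$ of $\fk$ whose weight is real. We extend it by zero on $\fp$ and write $\gamma=(h_\gamma,\cdot)$. It is zero when $\fk$ is semisimple.

\subsection{The critical level}
Let $\VV$ be the vacuum module of the affine Lie algebra of $\fg$ at the critical level. It is a graded vertex algebra, spanned by the vectors $a_{(k)}\cdots b_{(l)}\mathbf{1}$ with $a,\ldots,b\in\fg$ and $k,\ldots,l<0$. Write $\VV_\lambda$ for the Weyl module induced from $V_\lambda$. An oper for the Langlands dual Lie algebra has, in a local coordinate $s$, the canonical form
\begin{equation}\label{oper}
\partial_s+p_{-1}+\sum_{j=1}^rv_jp_j.
\end{equation}
We choose the $p_j$ with $\nu(p_j)=\varepsilon_jp_j$ and $\varepsilon_j=\pm1$. Under the Feigin--Frenkel isomorphism \cite{FF,F} the coefficient $v_j$ corresponds to a central vector $S_j\in\VV$ of degree $d_j$, with $\theta S_j=\varepsilon_jS_j$. Its symbol is an invariant polynomial $P_j$ of degree $d_j$ in the variables $a_{(-1)}$, and $P_1,\ldots,P_r$ freely generate $S(\fg)^{\fg}$. The vector $S_1$ is a multiple of $\sum_a(x_a)_{(-1)}^2\mathbf{1}$.

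On the punctured disc with coordinate $q$ write $v_j=\sum_mv_{j,m}q^{m-d_j}$. Let $\mathcal{I}_\lambda\subset\CC[v_{j,m}]$ be the ideal of the monodromy-free opers with regular singularity and residue determined by $\lambda$. It is homogeneous for $\deg v_{j,m}=m$. Modulo $\mathcal{I}_\lambda$, the $v_{j,m}$ vanish for $m<0$ and are constant for $m=0$.

\begin{thm}[\cite{FG,FFRy}]\label{known}
\begin{enumerate}
\item The coefficients of the fields $Y(S_j,q)$ on $\VV_\lambda$ satisfy the relations in $\mathcal{I}_\lambda$.
\item The quotient of $\CC[v_{j,m}]/\mathcal{I}_\lambda$ by the $v_{j,m}$ with $m\geq d_j$ has dimension $\dim V_\lambda$.
\item Let $f'\in\fg$ be principal nilpotent. For $q\in\CC^\times$ define $\textup{ev}_q:\VV\rightarrow\End(V_\lambda)$ by $\textup{ev}_q(\mathbf{1})=1$ and
\[
\textup{ev}_q(a_{(k)}X)=\textup{ev}_q(X)\bigl(\delta_{k,-1}(f',a)-q^ka\bigr)\qquad(k<0).
\]
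Then the algebra generated by all $\textup{ev}_q(S_j)$ has a cyclic vector in $V_\lambda$.
\end{enumerate}
\end{thm}

The algebra in (3) is the shift of argument algebra. Its image in $\End(V_\lambda)$ is Gorenstein by \cite{FFRy}, so the dual module is cyclic too. It therefore does not matter whether the algebra is defined by a homomorphism or, as here, by an anti-homomorphism.

Put $\fg_m:=\fk$ for even $m$ and $\fg_m:=\fp$ for odd $m$. Consider the twisted loop algebra $\fL:=\bigoplus_m\fg_mt^m=\fL_-\oplus\fk\oplus\fL_+$, and its central extension $\widehat{\fL}$ given by
\[
[at^m,bt^l]=[a,b]t^{m+l}-\tfrac{m}{4}\delta_{m,-l}(a,b).
\]
A smooth $\widehat{\fL}$-module is the same as a $\theta$-twisted $\VV$-module \cite{Li}. We write its fields $Y(X,u)$ as series in a square root $u$ of the usual variable $s$. They are determined by the following case of the twisted Jacobi identity. Let $\epsilon\in\{0,1\}$, $a\in\fg_\epsilon$, $k<0$ and $g(t):=t^\epsilon(t^2-u^2)^k$. Then
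\begin{equation}\label{Jac}
\sum_{l\geq0}\binom{\epsilon/2}{l}u^{\epsilon-2l}\,Y(a_{(k+l)}X,u)=(ag)_-Y(X,u)-Y(X,u)(ag)_+,
\end{equation}
where $(ag)_-$ and $(ag)_+$ are the expansions of $ag(t)$ in negative and in nonnegative powers of $t$.

Write $Y(S_j,u)=\sum_mS_{j,m}u^{m-2d_j}$. Here and below only indices $m$ with $(-1)^m=\varepsilon_j$ occur. The operator $S_{j,m}$ has degree $m$, where $\deg(at^{-m}):=m$. The $S_{j,m}$ commute with each other and with $\widehat{\fL}$. So the polynomial algebra $\fZ:=\CC[S_{j,m}]$ acts on all smooth $\widehat{\fL}$-modules by natural endomorphisms.

For a $\fk$-module $M$ let $\Ind M\simeq U(\fL_-)\otimes M$ be the induced $\widehat{\fL}$-module, with $\fL_+M=0$. We denote the generator of $\Ind\CC_\gamma\simeq U(\fL_-)$ by $1_\gamma$.

\section{Commuting boundary Gaudin Hamiltonians}\label{Sham}

\begin{defi}\label{defA}
Let $\{y_a\}$ be an orthonormal basis of $\fp$. We write $\cA$ for the centraliser of
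\[
Q:=\sum_a(y_at^{-1})^2+2h_\gamma t^{-2}
\]
in $U(\fL_-)^{\fk}$.
\end{defi}

The next result is a twisted version of Rybnikov's uniqueness theorem \cite{Ry1}.

\begin{prop}\label{cent}
The map $y\mapsto y1_\gamma$ is an algebra homomorphism from $\fZ$ onto $\cA$. The algebra $\cA$ is the polynomial algebra on the elements $S_{j,m}1_\gamma$ with $m\geq d_j$.
\end{prop}

\begin{proof}
An element $y\in\fZ$ acts on $\Ind\CC_\gamma=U(\fL_-)$ as right multiplication by $y1_\gamma$. Hence the map is a homomorphism onto a commutative subalgebra of $U(\fL_-)^{\fk}$. By \eqref{Jac}, $S_{1,2}1_\gamma$ is a nonzero multiple of $Q$, so this subalgebra lies in $\cA$.

Identify $S(\fL_-)$ with the polynomial functions on
\[
\cJ:=\Bigl\{\phi(u)=\sum_{l\geq0}\phi_lu^l\,\Bigm|\,\phi_l\in\fg_{l+1}\Bigr\}
\]
by $at^{-l-1}\mapsto(a,\phi_l)$. By \eqref{Jac} the symbol of $S_{j,d_j+l}1_\gamma$ is the coefficient $P_{j,l}$ of $u^l$ in $P_j(\phi(u))$. The $P_j$ are coordinates on the Kostant slice $f+\fg^e$, which is stable under $-\theta$. So the $P_{j,l}$ with $(-1)^{d_j+l}=\varepsilon_j$ are free coordinates on $\Sigma:=\cJ\cap(f+\fg^e[[u]])$. By induction on the PBW degree, it remains to show that the symbol $\Psi$ of an element of $\cA$ is a polynomial in the $P_{j,l}$.

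The function $\Psi$ is $K$-invariant and Poisson commutes with $(\phi_0,\phi_0)$. The latter means that it is killed by the vector field
\begin{equation}\label{flow}
\dot{\phi}_l=[\phi_0,\phi_{l+1}].
\end{equation}
Let $\fc$ be the centraliser in $\fg$ of a regular semisimple element of $\fp$. Put $\mathfrak{a}:=\fc\cap\fp$ and $\cJ_{\fc}:=\cJ\cap\fc[[u]]$.

We claim that a polynomial which is killed by \eqref{flow} and vanishes on $\cJ_{\fc}$ is zero. Suppose not. Write $\phi=c+\xi$ according to $\fg=\fc\oplus\fc^\perp$, and let $\Psi'$ be the part of the polynomial of lowest degree in $\xi$. This degree is positive, and $\Psi'$ is killed by the vector field
\[
\dot{c}_l=0,\qquad\dot{\xi}_l=[c_0,\xi_{l+1}]+[\xi_0,c_{l+1}].
\]
Take $l$ maximal such that $\Psi'$ depends on $\xi_l$. The terms containing $\xi_{l+1}$ give $(\partial\Psi'/\partial\xi_l,[c_0,\xi_{l+1}])=0$. This is impossible, because $\ad c_0$ is invertible on $\fc^\perp$ for generic $c_0\in\mathfrak{a}$. The claim follows.

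Now let $\phi,\phi'\in\cJ_{\fc}$ have the same invariants $P_j$ modulo some power of $u$, with $\phi_0$ regular. Then $\phi_0,\phi_0'\in\mathfrak{a}$ are $G$-conjugate, hence $N_K(\mathfrak{a})$-conjugate. If $\phi_0=\phi_0'$ then $\phi=\phi'$ modulo that power of $u$, since $\fc\rightarrow\fc/W$ is \'etale at $\phi_0$. So $\Psi|_{\cJ_{\fc}}$ is constant on the generic fibres of finitely many $P_{j,l}$, and is therefore a rational function $A(P)/B(P)$ of them. The claim gives $B(P)\Psi=A(P)$ on $\cJ$. Restricting to $\Sigma$ shows that $B$ divides $A$.
\end{proof}

For $\mu\in\fp$, the magnetic field, define an anti-homomorphism $\pi_{z,\mu}:U(\fL_-)\rightarrow\End(V)$ by
\[
\pi_{z,\mu}(at^{-m}):=\delta_{m,1}(\mu,a)-\sum_{i=1}^Nz_i^{-m}a_i.
\]
It restricts to a representation of $\cA$. \emph{Unless stated otherwise, $\cA$ and $\fZ$ act on $V$ through $\pi_{z,0}$.} This action commutes with $\fk$.

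Put $T(X,u):=\pi_{z,\mu}(Y(X,u)1_\gamma)$. Then $T(\mathbf{1},u)=1$, and \eqref{Jac} gives
\begin{equation}\label{rec}
\begin{split}
\sum_{l\geq0}\binom{\epsilon/2}{l}&u^{\epsilon-2l}\,T(a_{(k+l)}X,u)\\
&=T(X,u)\Bigl(\delta_{k,-1}(\mu,a)-(-u^2)^k\gamma(a)-\sum_{i=1}^Nz_i^\epsilon(z_i^2-u^2)^ka_i\Bigr).
\end{split}
\end{equation}
This recursion determines $T(X,u)$ by induction on the degree of $X$. It shows that $T(X,u)$ is a rational function of $u$ with poles only at $0$ and $\pm z_i$. The values of the $T(S_j,u)$ generate $\pi_{z,\mu}(\cA)$. Up to a nonzero factor and an additive constant, the residue of $T(S_1,u)$ at $z_i$ is $H_i+2z_i^{-1}(h_\gamma)_i+2\mu_i$.

\begin{lem}\label{basic}
\begin{enumerate}
\item $\pi_{z,\Ad_g\mu}(y)=g\,\pi_{z,\mu}(y)\,g^{-1}$ for $y\in\cA$ and $g\in K$.
\item $\pi_{cz,\mu/c}(\cA)=\pi_{z,\mu}(\cA)$ for $c\in\CC^\times$.
\item Let $*$ be the antilinear anti-involution of $\fg$ with $e_i^*=f_i$. If $z$ is real and $\mu^*=\mu$, then $\pi_{z,\mu}(\cA)$ is diagonalisable.
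\end{enumerate}
\end{lem}

\begin{proof}
Parts (1) and (2) hold because $\cA$ consists of $K$-invariants and is graded. For (3), note that $*$ commutes with $\theta$. Extend it to $U(\fL_-)$ by $(at^{-m})^*:=a^*t^{-m}$. Then $Q^*=Q$, so $\cA^*=\cA$. For the standard scalar product on $V$, the adjoint of $\pi_{z,\mu}(y)$ is $\pi_{z,\mu}(y^*)$. Hence $\pi_{z,\mu}(\cA)$ consists of commuting normal operators.
\end{proof}

\section{Cyclic vectors}\label{Scyc}

\begin{thm}\label{field}
Let $\mu\in\fp$ be regular in $\fg$. Then $\pi_{z,\mu}(\cA)$ has a cyclic vector in $V$. If moreover $z$ is real and $\mu^*=\mu$, then its spectrum on $V$ is simple.
\end{thm}

\begin{proof}
By Kostant and Rallis \cite{KR} there is a principal $\mathfrak{sl}_2$-triple $(e',h',f')$ with $e',f'\in\fp$ and $\mu\in f'+\fg^{e'}$. For $c>0$ put
\[
\mu_c:=c^{-1}\Ad(c^{-h'})\mu=cf'+O(c^{-3}).
\]
By Lemma \ref{basic}, $\pi_{cz,\mu_c}(\cA)$ is conjugate to $\pi_{z,\mu}(\cA)$.

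Fix $i$ and $q\in\CC^\times$. Consider \eqref{rec} for the parameters $(cz,\mu_c)$, at the point $u\sim cz_i$ with $c^2z_i^2-u^2=q$. Divide by $u^\epsilon$ and let $c\rightarrow\infty$. The last factor tends to $\delta_{k,-1}(f'/z_i,a)-q^ka_i$, and the coefficients of the terms with $l>0$ tend to zero. By induction on the degree, $T(X,u)$ tends to $\textup{ev}_q(X)$ acting on the $i$-th factor, for the principal nilpotent element $f'/z_i$.

By Theorem \ref{known}(3) there are a vector $v\in V$ and $\dim V$ monomials in the limit operators $\textup{ev}_q(S_j)_i$ which map $v$ to a basis of $V$. The corresponding monomials in $\pi_{cz,\mu_c}(\cA)$ do the same for large $c$. This proves cyclicity. A diagonalisable commutative algebra with a cyclic vector has simple spectrum, so the last statement follows from Lemma \ref{basic}(3).
\end{proof}

We now return to $\mu=0$. For a joint eigenvalue $\chi$ of $\cA$ on $V$, write the generalised eigenspace as
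\[
V_\chi=\bigoplus_\tau E_\tau\otimes\cH_{\tau,\chi},\qquad n_\chi(\tau):=\dim\cH_{\tau,\chi}.
\]
We put $n_\chi(\tau):=0$ if $\tau$ is not the highest weight of a finite dimensional $\fk$-module. We call $\tau$ a \emph{top type} of $\chi$ if it maximises $\tau(\rho^\vee)$ subject to $n_\chi(\tau)\neq0$. The following proof is modelled on \cite{Ry2}.

\begin{prop}\label{top}
If $\tau$ is a top type of $\chi$, then $\cH_{\tau,\chi}$ is a cyclic $\cA$-module. In particular $n_\chi(\tau)=1$ if $z$ is real.
\end{prop}

\begin{proof}
Grade $V=\bigoplus_dV^d$ by the eigenvalues of $\rho^\vee$. For $y\in\cA$ the map $\mu\mapsto\pi_{z,\mu}(y)$ is polynomial and $K$-equivariant. Its homogeneous part of degree $l$, evaluated at $f$, therefore lowers the grading by $l$. So $\pi_{z,f}(\cA)$ preserves the filtration $V^{\leq d}$, and the associated graded representation is $\pi_{z,0}$.

Let $V_\chi^f$ be the generalised $\chi$-eigenspace of $\pi_{z,f}$. It is a direct summand of $V$, hence cyclic by Theorem \ref{field}. Take $d:=\tau(\rho^\vee)$, which is the highest degree in $V_\chi$. Passing to generalised eigenspaces is exact. Hence $V_\chi^f$ lies in $V^{\leq d}$ and maps onto $V_\chi\cap V^d$. The latter has $\cH_{\tau,\chi}$ as a direct summand. The last statement follows from Lemma \ref{basic}(3).
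\end{proof}

\section{Weyl group symmetry of traces}\label{Str}

Let $\fN_\pm$ be the sum of $\fL_\pm$ and the positive, respectively negative, root spaces of $\fk$. Let $\MM(\Lambda_0)$ be the Verma module of $\widehat{\fL}$ with highest weight $\Lambda_0-\rk\in\ft^*$. View $V$ as an $\fL$-module by evaluation at $z_1,\ldots,z_N$. The algebra $\fZ$ acts, through the first factor, on the coinvariants
\[
H_0(\fN_-,\MM(\Lambda_0)\otimes V)\simeq V.
\]
For $y\in\fZ$ let $F_y(\Lambda_0,\Lambda)$ be the trace of $y$ on the weight space of weight $\Lambda-\rk$. This space is identified with the $(\Lambda-\Lambda_0)$-weight space of $V$. For fixed $\Lambda-\Lambda_0$ the trace is a polynomial in $\Lambda_0$. For any weight module $X$ with a commuting action of $y$ we write $\ch_yX:=\sum_\xi\Tr(y|X[\xi])e^\xi$.

\begin{prop}\label{sym}
$F_y(w\Lambda_0,w\Lambda)=F_y(\Lambda_0,\Lambda)$ for all $w\in\Gamma$.
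\end{prop}

\begin{proof}
We use the mechanism behind the dynamical Weyl group \cite{EV}. By \cite[Chapter 8]{Ka}, $\widehat{\fL}$ is an affine Kac--Moody algebra with nilpotent parts $\fN_\pm$. Its positive Chevalley generators are the simple root vectors of $\fk$ and the elements $at$, with $a$ a lowest weight vector of $\fp$. The reflections in their $\ft$-weights generate $\Gamma$. So we may assume that $w$ is the reflection in the weight $\alpha$ of such a generator $x^+$. Complete $x^+$ to an $\mathfrak{sl}_2$-triple $(x^+,h,x^-)$.

On a vector of weight $\Lambda-\rk$, the element $h$ acts by $\Lambda(\alpha^\vee)-1$. This is clear if $x^+\in\fk$. If $x^+=at$, then $h=\alpha^\vee-\frac{1}{2(\alpha,\alpha)}$, and the assertion amounts to $(\alpha,\alpha-2\rk)=\frac12$. This holds because the Casimir element of $\fk$, taken with respect to the Killing form of $\fg$, acts on $\fp$ by $\frac12$.

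By polynomiality we may assume that $\Lambda_0(\alpha^\vee)$ is a large positive integer. Then $\MM(w\Lambda_0)\subset\MM(\Lambda_0)$. This inclusion is parabolically induced from an inclusion $M'\subset M$ of Verma modules over the Levi subalgebra $\mathfrak{l}$ generated by $\ft$ and $x^\pm$. Tensor with $V$ and take coinvariants for the nilradical of the opposite parabolic subalgebra. We find that $y$ acts on $M\otimes V$ by an $\mathfrak{l}$-endomorphism which preserves $M'\otimes V$.

The element $x^-$ is injective on both modules, and its cokernels are the spaces of $\fN_-$-coinvariants. Hence
\[
\sum_\Lambda\bigl(F_y(\Lambda_0,\Lambda)-F_y(w\Lambda_0,\Lambda)\bigr)e^\Lambda=e^{\rk}(1-e^{-\alpha})\ch_y\bigl((M/M')\otimes V\bigr).
\]
The $\mathfrak{l}$-module $(M/M')\otimes V$ is finite dimensional. By the formula for $h$, the right hand side therefore changes sign under $w$. For large $\Lambda_0(\alpha^\vee)$ the two terms on the left are supported on opposite sides of the wall of $\alpha$. So $w$ interchanges them.
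\end{proof}

Let $D:=\sum_{w\in W_{\fk}}\det(w)e^{w\rk}$ be the Weyl denominator of $\fk$. We extend $F_y$ linearly to the group algebra in its first argument, so that $F_y(e^{\Lambda_0},\Lambda):=F_y(\Lambda_0,\Lambda)$.

\begin{cor}\label{trace}
Let $\gamma=0$, and let $y\in\fZ$ act on $V$ as the projector onto $V_\chi$. Let $\Lambda\in\ft^*$ be real and $x\in\Gamma$, and suppose that $(x^{-1}\Lambda,\alpha)\geq0$ for all $\alpha\in R_{\fk}^+$. Then
\[
F_y(xD,\Lambda)=n_\chi(x^{-1}\Lambda-\rk).
\]
\end{cor}

\begin{proof}
The functor $M\mapsto H_0(\fL_-,\Ind M\otimes V)\simeq M\otimes V$ on $\fk$-modules is exact, and $y$ acts on it by a natural endomorphism. For the trivial module this endomorphism is $\pi_{z,0}(y1_\gamma)$.

If $M$ is the Verma module of highest weight $\Lambda_0-\rk$, then $M\otimes V$ is free over the negative nilpotent subalgebra of $\fk$. The Euler--Poincar\'e principle gives $D\ch_y(M\otimes V)=\sum_\Lambda F_y(\Lambda_0,\Lambda)e^\Lambda$. From the BGG resolution of the trivial module we obtain
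\[
D\,\ch V_\chi=D\ch_yV=\sum_\Lambda F_y(D,\Lambda)e^\Lambda.
\]
Now compare the coefficients of $e^{x^{-1}\Lambda}$, using Weyl's character formula and Proposition \ref{sym}.
\end{proof}

\begin{cor}\label{orbit}
The weights $\tau+\gamma+\rk$ with $n_\chi(\tau)\neq0$ lie in a single $\Gamma$-orbit.
\end{cor}

\begin{proof}
The degree preserving coefficient of $Y(X,u)$ acts on $M\subset\Ind M$ by an element $\zeta(X)\in U(\fk)$. By \eqref{Jac} it is determined by $\zeta(\mathbf{1})=1$ and
\[
\sum_{l\geq0}\binom{\epsilon/2}{l}\zeta(a_{(k+l)}X)=(-1)^{k+1}\delta_{\epsilon,0}\,\zeta(X)a.
\]
Comparing with \eqref{rec} for $\mu=0$, we get by induction that
\begin{equation}\label{inf}
\lim_{u\rightarrow\infty}u^{2\deg X}\,T(X,u)=\zeta(X)|_{\CC_\gamma\otimes V}.
\end{equation}
So the $\zeta(S_j)$ act on $\CC_\gamma\otimes V$ by elements of $\pi_{z,0}(\cA)$.

The element $\zeta(S_j)$ is central in $U(\fk)$. Let $\zeta_j(\Lambda)$ be its eigenvalue on a module of highest weight $\Lambda-\rk$. Proposition \ref{sym}, for $N=0$ and $y=S_{j,0}$, shows that $\zeta_j$ is $\Gamma$-invariant. It has degree at most $d_j$, and its part of degree $d_j$ is $P_j|_{\ft}$. Hence the $\zeta_j$ generate $S(\ft)^\Gamma$ and separate the $\Gamma$-orbits. By \eqref{inf} the numbers $\zeta_j(\tau+\gamma+\rk)$ are determined by $\chi$.
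\end{proof}

We write $\Lambda_\chi$ for the dominant element of this orbit. If $\nu=1$, $\gamma=0$ and $\Lambda_\chi$ is regular and integral, the $\fk$-types allowed by Corollary \ref{orbit} form a multiplet in the sense of \cite{GKRS}.

\section{A Fourier identity for Weyl denominators}\label{Sfour}

In this section $\fg$ is of type $A_{2n-1}$, $D_n$ ($n\geq4$), $E_6$, $E_7$, $E_8$ or $G_2$, and $\nu$ is arbitrary. Let $I$ be the set of $\nu$-fixed nodes of the Dynkin diagram. It is a connected subdiagram. Put
\[
\EE:=\bigoplus_{i\in I}\mathbb{F}_2\,\alpha_i^\vee,\qquad b(\alpha_i^\vee,\alpha_j^\vee):=\alpha_i(\alpha_j^\vee)\bmod2.
\]
The form $b$ is alternating and may be degenerate. We call a subspace $\LL\subseteq\EE$ \emph{Lagrangian} if $\LL^\perp=\LL$.

\begin{lem}\label{rho}
The weight $\rk$ is dominant. The set $I_0:=\{i\,|\,(\rk,\overline{\alpha}_i)=0\}$ consists of pairwise non-adjacent nodes of $I$, and $\LL_0:=\textup{span}\{\alpha_i^\vee\,|\,i\in I_0\}$ is Lagrangian.
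\end{lem}

\begin{proof}
In the present types $\nu$ acts trivially on the root spaces of $\nu$-fixed roots. So $R_{\fk}$ consists of the $\overline{\beta}$ with $\nu\beta\neq\beta$, together with the $\nu$-fixed roots of even height.

If $i\notin I$ then $\overline{\alpha}_i\in R_{\fk}^+$, so $(\rk,\overline{\alpha}_i)>0$. For $i\in I$ put $c_i:=\rk(\alpha_i^\vee)$. In type $G_2$, $\rk$ is the highest short root, so $\{c_1,c_2\}=\{0,1\}$. In the other types $\alpha_i+\alpha_j$ is a simple root of $\fk$ for adjacent $i,j\in I$, so $c_i+c_j=1$. It remains to find one value.
\begin{enumerate}
\item If $\nu=1$ and $\fg=\mathfrak{sl}_{2n}$, then $\fk=\mathfrak{s}(\mathfrak{gl}_n\oplus\mathfrak{gl}_n)$ and $c_1=0$.
\item If $\nu=1$ and $\fg$ is of type $D$ or $E$, let $i$ be the branch node. The sum of $\alpha_i$ and its three neighbours is a simple root of $\fk$. So $c_i+3(1-c_i)=1$, and $c_i=1$.
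\item If $\nu\neq1$, then $I$ is a path with an end $i$ adjacent to a node $j\notin I$. The roots $\overline{\alpha}_j$ and $\overline{\alpha}_i+\overline{\alpha}_j$ are simple roots of $\fk$ of the same length. So $c_i=0$.
\end{enumerate}
Thus the $c_i$ take the values $0$ and $1$ alternately. This proves the first two assertions and shows that $\LL_0\subseteq\LL_0^\perp$.

Suppose that $J\subseteq I\setminus I_0$ is nonempty and that $\sum_{j\in J}\alpha_j^\vee\in\LL_0^\perp$. Then every node of $I_0$ has an even number of neighbours in $J$. Nodes of $I_0$ have at most two neighbours in $I$, so connectedness forces $J=I\setminus I_0$. But in each case $I_0$ contains an end node of $I$, and this node has exactly one neighbour in $J$. The contradiction shows that $\LL_0^\perp=\LL_0$.
\end{proof}

For $v\in\EE$ let $R_v\subseteq\overline{R}$ be the root system of the fixed point subalgebra of $\theta\circ\exp(\pi\sqrt{-1}\ad v)$. It consists of the $\overline{\beta}$ with $\nu\beta\neq\beta$, together with the $\nu$-fixed roots $\beta$ for which $\beta(\rho^\vee+v)$ is even. In particular $R_0=R_{\fk}$. Let $s_i\in\Gamma$ be the reflection in $\overline{\alpha}_i$. There are two cases.
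\begin{enumerate}
\item[(a)] If $i\notin I$ or $b(\alpha_i^\vee,v)=1$, then $\overline{\alpha}_i\in R_v$ and $s_iR_v=R_v$.
\item[(b)] Otherwise $\overline{\alpha}_i\notin R_v$. Moreover $s_i(\rho^\vee+v)\equiv\rho^\vee+v+\alpha_i^\vee$ modulo $2\ZZ\alpha_i^\vee$, so $s_iR_v^+=R_{v+\alpha_i^\vee}^+$.
\end{enumerate}
Hence every $\Gamma$-conjugate of $R_0$ is some $R_v$. Define
\[
D_v:=\prod_{\alpha\in R_v^+}(e^{\alpha/2}-e^{-\alpha/2})\quad\textup{if }R_v\in\Gamma R_0,\qquad D_v:=0\quad\textup{otherwise}.
\]
In the first case we can choose $x\in\Gamma$ with $xR_0^+=R_v^+$, and then $D_v=xD$.

\begin{thm}\label{Fourier}
For all $v\in\EE$ we have
\[
D_v=\frac{1}{|\LL_0|}\sum_{v'\in\EE}(-1)^{b(v,v')}D_{v'}.
\]
\end{thm}

\begin{proof}
On functions $\psi:\EE\rightarrow\CC$ define $(\mathcal{F}\psi)(v):=|\LL_0|^{-1}\sum_{v'}(-1)^{b(v,v')}\psi(v')$. For $i\in I$ let $X_i$ be translation by $\alpha_i^\vee$, and let $Z_i$ be multiplication by $(-1)^{b(\alpha_i^\vee,\cdot)}$. These two operators commute, and
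\[
\mathcal{F}X_i=Z_i\mathcal{F},\qquad\mathcal{F}Z_i=X_i\mathcal{F}.
\]
So $\mathcal{F}$ commutes with $\Theta_i:=\frac12(1+X_i)(1+Z_i)-1$. For $i\notin I$ put $\Theta_i:=-1$.

Write $D_v=\sum_{\xi\in\Gamma\rk}\psi_\xi(v)e^\xi$. We have $s_iD_v=-D_v$ in case (a) and $s_iD_v=D_{v+\alpha_i^\vee}$ in case (b). This means that $\psi_{s_i\xi}=\Theta_i\psi_\xi$. It therefore suffices to prove $\mathcal{F}\psi_\xi=\psi_\xi$ for $\xi=\rk$. We will show that $\psi_{\rk}$ is the indicator function of $\LL_0$. This function is fixed by $\mathcal{F}$, by Lemma \ref{rho}.

Let $v=\sum_{i\in J}\alpha_i^\vee$ with $J\subseteq I_0$, and put $s_J:=\prod_{i\in J}s_i$. Then $R_v^+=s_JR_0^+$ by (b). Since $s_J$ fixes $\rk$, we get $\psi_{\rk}(v)=1$.

Conversely, suppose that $\psi_{\rk}(v)\neq0$, and write $R_v^+=xR_0^+$. The only exponent in $D_v$ which is dominant for $R_v^+$ is $x\rk$. Since $\rk$ is dominant, $x\rk=\rk$. The stabiliser of $\rk$ is generated by the $s_i$ with $i\in I_0$, so $x=s_J$ for some $J\subseteq I_0$. Hence $R_v=R_{v'}$ for some $v'\in\LL_0$. Then $b(\alpha_i^\vee,v-v')=0$ for all $i\in I$, so $v-v'\in\LL_0^\perp=\LL_0$.
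\end{proof}

\begin{rema}
For $\fg=\mathfrak{sl}_{2n}$, $\nu=1$ and $v=0$ this is the identity used by Gunson \cite{Gu} to prove Dyson's conjecture on superpositions of random matrix spectra. For $n=2$ it is Ptolemy's relation. The operators $1+\Theta_i$ are Temperley--Lieb generators of Potts type.
\end{rema}

\section{The joint spectrum}\label{Smain}

\subsection{Multiplets and simplicity}

\begin{thm}\label{multiplet}
Let $\fg$ be as in Section \ref{Sfour} and $\gamma=0$. Let $\chi$ be a joint eigenvalue of $\cA$ on $V$.
\begin{enumerate}
\item $n_\chi(\tau)\leq n_\chi(\Lambda_\chi-\rk)$ for all $\tau$.
\item Let $z$ be real. Then $V_\chi$ is a multiplicity-free $\fk$-module. There is a Lagrangian subspace $\LL_\chi\subseteq\EE$ such that the set of its highest weights is
\[
\{x^{-1}\Lambda_\chi-\rk\,\,|\,\,x\in\Gamma,\ xR_0^+=R_v^+\textup{ for some }v\in\LL_\chi\},
\]
and $R_v\in\Gamma R_0$ for all $v\in\LL_\chi$.
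\item Let $z$ be real and $\Lambda$ dominant. The number of joint eigenvalues $\chi$ with $\Lambda_\chi=\Lambda$ equals the multiplicity of $E_{\Lambda-\rk}$ in $V$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose $y\in\fZ$ which acts on $V$ as the projector onto $V_\chi$, and put
\[
\psi(v):=F_y(D_v,\Lambda_\chi)\qquad(v\in\EE).
\]
If $R_v^+=xR_0^+$, then $\psi(v)=n_\chi(x^{-1}\Lambda_\chi-\rk)$ by Corollary \ref{trace}. If $R_v\notin\Gamma R_0$, then $\psi(v)=0$. So $\psi$ takes nonnegative integer values.

Every nonzero $n_\chi(\tau)$ is one of these values. Indeed, $\tau+\rk=x^{-1}\Lambda_\chi$ for some $x\in\Gamma$ by Corollary \ref{orbit}. Then $\Lambda_\chi$ is strictly positive on $xR_0^+$, so $xR_0^+=R_v^+$ for some $v$.

By Theorem \ref{Fourier},
\begin{equation}\label{ineq}
\psi(v)=\frac{1}{|\LL_0|}\sum_{v'}(-1)^{b(v,v')}\psi(v')\leq\frac{1}{|\LL_0|}\sum_{v'}\psi(v')=\psi(0).
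\end{equation}
This proves (1). In particular $\Lambda_\chi-\rk$ occurs in $V_\chi$. It is a top type, because the dominant weight maximises the value at $\rho^\vee$ on its $\Gamma$-orbit.

Now let $z$ be real. Proposition \ref{top} gives $\psi(0)=1$, which proves (3). So $\psi$ is the indicator function of a subset $\LL_\chi\subseteq\EE$. A vector $v$ lies in $\LL_\chi$ if and only if equality holds in \eqref{ineq}, that is, if and only if $b(v,\LL_\chi)=0$. Hence $\LL_\chi=\LL_\chi^\perp$, which proves (2).
\end{proof}

We now allow all simple Lie algebras.

\begin{thm}\label{main}
Let $\theta$ be a quasi-split involution of $\fg$, and let $z_1,\ldots,z_N$ be nonzero real numbers with distinct squares. Assume one of the following.
\begin{enumerate}
\item $\fg$ is of type $A$, $B$, $D$, $E$ or $G$, and $\gamma=0$.
\item $\fg=\mathfrak{sp}_{2n}$, and $\gamma=c\cdot\textup{tr}$ on $\fk=\mathfrak{gl}_n$ with $c\in\mathbb{R}\setminus\frac12\ZZ$.
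\item $\tau+\gamma+\rk$ is dominant.
\end{enumerate}
Then $\cA$ is diagonalisable with simple spectrum on $\Hom_{\fk}(E_\tau,V_{\lambda_1}\otimes\cdots\otimes V_{\lambda_N})$.
\end{thm}

\begin{proof}
We have to show that $n_\chi(\tau)\leq1$. Under assumption (3), $\tau$ is a top type of every $\chi$ in which it occurs, by Corollary \ref{orbit}. So Proposition \ref{top} applies. The types of Section \ref{Sfour} are covered by Theorem \ref{multiplet}.

In the remaining cases we show that all $\fk$-types in $V_\chi$ have the same multiplicity, which suffices by Proposition \ref{top}. Let $\tau$ and $\tau'$ occur in $V_\chi$, and put $\Lambda:=\tau+\gamma+\rk$ and $\Lambda':=\tau'+\gamma+\rk$. By Corollary \ref{orbit} we have $\Lambda'=x\Lambda$ for some $x\in\Gamma$. If $x\in W_{\fk}$ then $\tau=\tau'$.

\emph{Type $A_{2n}$ with $\nu\neq1$.} Here $\fk=\mathfrak{so}_{2n+1}$ and $\Gamma=W_{\fk}$.

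\emph{Type $A_{2n}$ with $\nu=1$.} Here $\fk=\mathfrak{s}(\mathfrak{gl}_{n+1}\oplus\mathfrak{gl}_n)$. For $\beta\in R$ the numbers $\Lambda(\beta^\vee)$ and $\Lambda'(\beta^\vee)$ are integers if and only if $\beta\in R_{\fk}$. So $x$ preserves $R_{\fk}$. The two blocks have different sizes, hence $x\in W_{\fk}$.

\emph{Type $C_n$.} All coordinates of $\Lambda$ and $\Lambda'$ lie in $c+\frac{n-1}{2}+\ZZ$. This set is disjoint from its negative. So $x$ changes no signs, and $x\in W_{\fk}$.

\emph{Type $B_n$.} Here $\fk=\mathfrak{so}_{2p}\oplus\mathfrak{so}_{2(n-p)+1}$ with $p=\lceil n/2\rceil$. In one block the coordinates of $\Lambda$ are integers, and in the other they lie in $\frac12+\ZZ$. Since $\Lambda'-\Lambda\in\ZZ^n$, the signed permutation $x$ preserves the blocks. So $\Lambda'\in\{\Lambda,s\Lambda\}$, where $s\in\Gamma$ changes the sign of the last coordinate of the first block. We have $sR_{\fk}^+=R_{\fk}^+$ and $sD=D$. Corollary \ref{trace} now gives $n_\chi(\tau)=n_\chi(\tau')$.
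\end{proof}

\begin{rema}
We do not know whether assumption (3) can be dropped for $F_4$, or for $C_n$ ($n\geq3$) with $\gamma=0$. In these types the Cartan matrix is not symmetric modulo $2$, so the argument of Section \ref{Sfour} does not apply.
\end{rema}

\subsection{Equivariant opers}\label{Sop}
In this subsection $\fg$ and $\gamma$ are arbitrary and $z$ may be complex. Consider rational functions $v_1(u),\ldots,v_r(u)$ with $v_j(-u)=\varepsilon_jv_j(u)$ and with poles only at $0$ and $\pm z_i$. By \eqref{oper}, with $s=u^2$, they define an oper on the $u$-line which is invariant under $u\mapsto-u$ combined with $\nu$. We call it an \emph{equivariant oper}. Write the expansions of $v_j$ at $0$ and at $z_i$ as
\[
v_j=\sum_mv_{j,m}^{(0)}u^{m-2d_j},\qquad v_j=\sum_mv_{j,m}^{(i)}(u^2-z_i^2)^{m-d_j}.
\]

By Proposition \ref{cent}, each $S_{j,m}1_\gamma$ with $m<d_j$ is a unique polynomial $B_{j,m}$ in the $S_{l,k}1_\gamma$ with $k\geq d_l$. It is homogeneous of degree $m$ and depends only on $(\fg,\theta,\gamma)$. We say that an equivariant oper satisfies the \emph{boundary condition} if
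\[
v_{j,m}^{(0)}=B_{j,m}\bigl(v_{l,k}^{(0)}\,:\,k\geq d_l\bigr)\qquad(m<d_j).
\]
For $m\leq0$ this prescribes a regular singularity with fixed residue, and for $m>0$ it imposes finitely many further equations. For $\fg=\mathfrak{sl}_2$ there are no further equations.

\begin{thm}\label{opers}
The assignment $v_j(u):=\chi(T(S_j,u))$ is a bijection from the joint eigenvalues $\chi$ of $\cA$ on $V$ onto the equivariant opers which
\begin{enumerate}
\item satisfy the boundary condition at $0$,
\item satisfy the no-monodromy relations $\mathcal{I}_{\lambda_i}$ at $z_i$, for $1\leq i\leq N$,
\item have a regular singularity at $\infty$, that is, $v_j=O(u^{-2d_j})$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\mathcal{R}$ be the coordinate ring of the scheme of equivariant opers which satisfy (1), (2) and the weaker condition $v_j=O(u^{-d_j-1})$ at $\infty$. We first show that the functions $T(S_j,u)$ for $\mu=f$ satisfy these conditions. Condition (1) holds by definition. By \eqref{rec} we have $T(S_j,u)=P_j(\mu)u^{-d_j}+O(u^{-d_j-1})$ at $\infty$, and $P_j(f)=0$.

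For (2) fix $i$. Let $\mathfrak{o}$ be the Lie algebra spanned by the functions $at^\epsilon(t^2-z_i^2)^k$ with $\epsilon\in\{0,1\}$, $a\in\fg_\epsilon$ and $k<0$. It acts on $\VV_{\lambda_i}$ by expansion at $z_i$ in the coordinate $t^2-z_i^2$; the cocycle vanishes on $\mathfrak{o}$ by the residue theorem. It acts on the other $V_{\lambda_l}$ by evaluation. Take the coinvariants of $\VV_{\lambda_i}\otimes\bigotimes_{l\neq i}V_{\lambda_l}$ with respect to the character
\[
x\mapsto\bigl(\mu,\lim_{t\rightarrow\infty}tx(t)\bigr)-\gamma(x(0))
\]
of $\mathfrak{o}$. They are identified with $V$, because $\mathfrak{o}$ is complementary to $\fg[[t^2-z_i^2]]$.

For $v\in V$ let $T'(X)v$ be the class of $Y(X,u^2-z_i^2)v$, where the untwisted field acts on $\VV_{\lambda_i}$. The untwisted Jacobi identity has the form \eqref{Jac}, with $(ag)_-$ now expanded in powers of $u^2-z_i^2$ and $(ag)_+$ in powers of $t^2-z_i^2$. The coefficients of $(ag)_-$ lie in $\mathfrak{o}$, so they can be moved to the other factors and the character. The element $(ag)_+$ acts on $v$ as $g(z_i)a_i$. Hence $T'$ satisfies \eqref{rec}, and $T'(S_j)$ is the expansion of $T(S_j,u)$ at $z_i$. The coefficients of $Y(S_j,\cdot)$ are endomorphisms of $\VV_{\lambda_i}$, so they descend to the coinvariants. Condition (2) now follows from Theorem \ref{known}(1).

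We obtain a surjection $\mathcal{R}\rightarrow\pi_{z,f}(\cA)$, and its target has dimension $\dim V$ by Theorem \ref{field}. We show that $\dim\mathcal{R}\leq\dim V$. The function $u^{d_j}v_j$ vanishes at $\infty$, so it is the sum of its polar parts. Hence every coefficient of $v_j$ is a linear combination of the $v_{j,m}^{(i)}$ with $0\leq i\leq N$ and $0\leq m<d_j$. Those with $m=0$ are constants. Filter $\mathcal{R}$ by giving these generators degree $m$.

A coefficient $v_{j,m}^{(i)}$ with $m\geq d_j$ then has filtration degree less than $m$. So every homogeneous relation in (1) or (2) remains valid in $\textup{gr}\,\mathcal{R}$ after these coefficients are replaced by zero. Condition (1) kills the $v_{j,m}^{(0)}$ with $0<m<d_j$ in $\textup{gr}\,\mathcal{R}$. By Theorem \ref{known}(2), condition (2) then gives $\dim\textup{gr}\,\mathcal{R}\leq\prod_i\dim V_{\lambda_i}$.

Thus $\mathcal{R}\simeq\pi_{z,f}(\cA)$, and the points of $\mathcal{R}$ are the joint eigenvalues of $\pi_{z,f}$. By the first paragraph of the proof of Proposition \ref{top}, these are the joint eigenvalues of $\pi_{z,0}$. They all satisfy (3), by \eqref{inf}.
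\end{proof}

\section{Examples}\label{Sex}

\begin{eg}
Let $\fg=E_8$, so that $\fk=\mathfrak{so}_{16}$. The form $b$ on $\EE=\mathbb{F}_2^8$ is nondegenerate. There are $135$ elements $x\in W$ with $xR_0^+\subset R^+$, and the root systems $xR_0$ are distinct. So a regular $\Lambda_\chi$ allows $135$ different $\fk$-types. For real $z$, Theorem \ref{multiplet} says that $V_\chi$ contains exactly $16$ of them, each once, and that $E_{\Lambda_\chi-\rk}$ is always among them.
\end{eg}

\begin{eg}
Let $\fg$ be as in Section \ref{Sfour}, and let $\Lambda$ be the dominant element of $\Gamma(\tau+\rk)$. Summing Theorem \ref{multiplet}(1) over $\chi$ gives $\dim\cH_\tau\leq\dim\cH_{\Lambda-\rk}$. For $\fg=\mathfrak{sl}_{2n}$ and $\nu=1$ this is an inequality between Littlewood--Richardson coefficients of the kind studied in \cite{LPP}. For real $z$ our result refines it: $\cH_\tau$ is isomorphic to a submodule of the $\cA$-module $\cH_{\Lambda-\rk}$.
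\end{eg}

Finally take $N=1$ and $z_1=1$. The formula for $\pi_{z,0}$ then defines a map into $U(\fg)$. The image $\cA_{\fg}$ of $\cA$ is a commutative subalgebra of $U(\fg)^{\fk}$.

\begin{cor}\label{label}
Assume \textup{(1)} or \textup{(2)} of Theorem \ref{main}.
\begin{enumerate}
\item $\cA_{\fg}$ has simple spectrum on $\Hom_{\fk}(E_\tau,V_\lambda)$ for all $\lambda$ and $\tau$.
\item Let $\theta$ be the Chevalley involution, and let $G_{\mathbb{R}}\subset G$ be the split real form with Cartan involution $\theta$. Let $I(\eta,\lambda)$ be its minimal principal series, with discrete parameter $\eta$ and continuous parameter $\lambda$. For fixed $\eta$ and $\tau$, the algebra $\cA_{\fg}$ has simple spectrum on $\Hom_{\fk}(E_\tau,I(\eta,\lambda))$ for all $\lambda$ outside an algebraic hypersurface.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) is a special case of Theorem \ref{main}. In (2), Frobenius reciprocity identifies the multiplicity space with a space independent of $\lambda$, on which $U(\fg)^{\fk}$ acts polynomially in $\lambda$. Simplicity of the spectrum is a Zariski open condition, so it suffices to find one good value of $\lambda$.

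Every finite dimensional irreducible module embeds in a principal series representation. The discrete parameter depends only on the highest weight modulo twice the weight lattice, and every $\eta$ occurs. By Kostant's branching law \cite{Ko}, the embedding is bijective on the $\tau$-isotypic components once the highest weight is sufficiently far from the walls. Now apply (1).
\end{proof}

The spaces in Corollary \ref{label}(2) are the spaces of boundary states from which the $N$-point spherical functions of \cite{SR} are built. For generic $\lambda$ the boundary Gaudin Hamiltonians thus provide them with a basis which is unique up to scaling.

\end{document}
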